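\documentclass[a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\Hilden}[1]{\mathbf{H}_{#1}}
\newcommand{\Braid}[1]{\mathbf{B}_{#1}}
\newcommand{\X}[1]{\mathbf{X}_{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathcal{S}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title{The double coset problem for Hilden's subgroup\\ of the braid group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The double cosets of Hilden's subgroup in the braid group on $2n$ strings
  correspond to the $n$--bridge positions of links. We give an algorithm that
  decides whether two braids lie in the same double coset, with no restriction
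  on $n$ or on the links. The proof replaces an arbitrary equivalence between
  two plats by a path in a finite graph that can be constructed in advance.
\end{abstract}

\section{Introduction}

Regard the braid group $\Braid{2n}$ as the mapping class group of a punctured
disc, and join the punctures in pairs by $n$ unknotted arcs in the half-space
above the disc. Hilden's group $\Hilden{2n}$ consists of the braids that extend
over the half-space preserving these arcs. Its study began with
Hilden~\cite{Hilden}, and Tawn~\cite{Tawn} gave a finite presentation.

The plat closure of a braid comes with a bridge sphere, which we co-orient
towards the upper arcs. Two braids lie in the same double coset of
$\Hilden{2n}$ exactly when an orientation preserving homeomorphism of $S^3$
carries one link and co-oriented bridge sphere to the other
\cite{Birman,Hovland2}. Birman~\cite{Birman} proved that double cosets and
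stabilisation together account for all plats of a link. So double cosets are to
plats what conjugacy classes are to closed braids, and the problem of
recognising them, which goes back to \cite{Birman,Hilden}, is the counterpart of
the conjugacy problem. We solve it.

\begin{theorem}\label{main}
  There is an algorithm which, given $n$ and $\beta,\beta'\in\Braid{2n}$,
  decides whether $\beta'\in\Hilden{2n}\,\beta\,\Hilden{2n}$.
\end{theorem}

\begin{corollary}\label{list}
  Given a link and $n$, only finitely many double cosets in $\Braid{2n}$ have
  that link as their plat closure, and there is an algorithm that lists them
  without repetition.
\end{corollary}

We make no claim about running time. The finiteness in Corollary~\ref{list} was
conjectured by Ozawa~\cite{Ozawa}.

Membership of $\Hilden{2n}$ is decidable~\cite{TawnThesis}. A solution of the
double coset problem was proposed in~\cite{Hovland1}. Its Lemma~3.4 needs the
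two Hilden factors to be positive braids, which already fails for
$\sigma_1\sigma_2$ and $\sigma_3^2\sigma_2$, and the later
paper~\cite{Hovland2} treats the problem as open. The closest results concern
Heegaard splittings. Johnson~\cite{Johnson} classifies them algorithmically in
manifolds with partially flat angled ideal triangulations, and
Colding--Gabai--Ketover~\cite{CGK} do so in non-Haken hyperbolic manifolds. Both
exclude essential tori. We cannot, and twisting along such a torus may give one
link infinitely many non-isotopic $3$--bridge spheres~\cite{Jang}.

From \cite{Johnson,CGK} we take the plan of searching a finite graph of surfaces
of bounded weight. We also use thin position for a $1$--skeleton
\cite{Thompson}, Bachman's idea of thinning a one-parameter
family~\cite{Bachman}, combinatorial area~\cite{Lackenby}, and surgery on level
spheres as in \cite{HatcherSmale,Schultens}. The tori are dealt with by two
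further devices. Ideal edges are allowed to slide along them, and the Seifert
pieces are cut along surfaces on which no essential curve has self-linking
number zero. A sphere cannot meet such a surface in an essential circle.

Section~\ref{method} replaces bridge spheres by functions. In
Section~\ref{graph} we define finite graphs $\X{N}$ and show that a path of
functions of small width gives a path in $\X{N}$. Section~\ref{peaks} is a
general method for reducing width. The pieces of the link exterior are treated
in Sections~\ref{rigid} and~\ref{blocks}, and the algorithm is assembled in
Section~\ref{calc}.

\section{The method}\label{method}

Until Section~\ref{calc}, $L\subset S^3$ is a non-split link and $n$ is fixed.
Rather than follow a bridge sphere through an isotopy we follow a function. This
lets us compress the sphere without losing track of it.

\begin{definition}
  A \emph{planar function} is a Morse function $F\colon S^3\to\R$ such that
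  every component of a regular level is a sphere, and $F|L$ is a Morse function
  with $2n$ critical points, each a local extremum of $F$. These spheres,
  co-oriented by $F$, are its \emph{leaves}. A \emph{path} is a smooth family of
  planar functions, with finitely many birth--death points off $L$ allowed.
  Planar functions $F$ for $L$ and $F'$ for $L'$ are \emph{equivalent} if there
  is a path from $F$ to $F'\circ h$, for some orientation preserving
  diffeomorphism $h$ of $S^3$ with $h(L)=L'$.
\end{definition}

The components of the levels of $F$ form a tree. A saddle of index $1$ merges
two leaves and a saddle of index $2$ splits one. A birth creates points of
indices $0,1$ or $2,3$, since one of indices $1,2$ would create a torus.

\begin{lemma}\label{compress}
  Let $D$ be a disc disjoint from $L$, whose boundary lies in a regular level
  $F=t$ and which is transverse to that level along its boundary. After a path
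  supported near $D$ and away from $\partial D$, the function $F|D$ has one
  critical point, with value as close to $t$ as we like. We may arrange either
  that this point is a saddle of $F$ with $D$ as its descending or ascending
  disc, or that $F$ increases there towards a prescribed side of $D$.

  Along the path, levels change only by isotopy, compression and the addition of
  spheres. The number of circles of a level in $D$ grows by at most two.
\end{lemma}
\begin{proof}
  Suppose first that $F|D$ has one critical point, say a maximum. Create there a
  pair of critical points of indices $2$ and $3$, with $D$ descending from the
  first, and lower that point along $D$. The levels it passes are compressed
  along subdiscs of $D$, so they remain unions of spheres. Pushing $D$ off the
  saddle to either side gives the second alternative. The disc is then nearly
  horizontal, ie close to a disc in a leaf.

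  In general the level components of $F|D$ form a tree rooted at $\partial D$.
  Take a saddle of $F|D$ furthest from the root. One lobe of its figure of eight
  bounds a disc containing just one critical point. Apply the first case to this
  disc, slightly shrunk. Push it to the side on which it forms, together with a
  neighbourhood of the saddle, a graph over a leaf. Tilting this graph cancels
  the extremum with the saddle. Now use induction, absorbing the isotopies of
  $D$ into $F$.
\end{proof}

In particular, if $\St$ is a union of leaves and $D\cap\St=\partial D$, we can
deform $F$ so that the compression of $\St$ along $D$ is a union of leaves.

\begin{lemma}\label{ball}
  Two planar functions that agree outside a ball disjoint from $L$ are joined by
  a path supported in a slightly larger ball.
\end{lemma}
\begin{proof}
  Take a sphere just outside the ball. Remove from it a small disc about an
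  extremum and compress along the rest, in the same way for both functions. They
  now have a common leaf that encloses the ball and bounds a ball missing $L$.

  Inside this leaf take a saddle furthest from the boundary in the tree. It has
  two leaves on one side, and at least one of them shrinks directly to an
  extremum. Cancel this extremum with the saddle. Repeating leaves each function
  with a single critical point in the ball. Two such functions are joined
  relative to the boundary, by the theorems of Smale and Cerf on diffeomorphisms
  of $S^2$ and $D^3$~\cite{Cerf}.
\end{proof}

A \emph{compression body} is a submanifold $C$ of $S^3$ bounded by spheres, one
of which is distinguished as $\partial_+C$, with the following property. There
are disjoint discs in $C\setminus L$, with boundary in $\partial_+C$, that cut
$(C,C\cap L)$ into products $(S^2,\text{points})\times I$, one on each of the
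other boundary spheres, and balls each containing one unknotted arc. These last
arcs are the \emph{bridge arcs}.

\begin{definition}
  A \emph{state} is a non-empty finite union of disjoint co-oriented spheres,
  each meeting $L$ and transverse to it, that cuts $S^3$ into compression bodies
  with $2n$ bridge arcs in all. On each compression body the co-orientation must
  point inwards along $\partial_+C$ and outwards along the other spheres, or the
  reverse. A planar function is \emph{adapted} to a state if these spheres are
  among its co-oriented leaves.
\end{definition}

An $n$--bridge sphere is a state with one component.

\begin{lemma}\label{adapted}
  Every state has an adapted function, and any two are equivalent.
\end{lemma}
\begin{proof}
  A compression body carries a standard function with one saddle for each disc
  and one extremum for each bridge arc. The spheres are the edges of a tree, so
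  the boundary values can be made to match.

  Let $F$ be any adapted function. Then $F|L$ has one critical point on each
  bridge arc and no others. Choose discs for every compression body and apply
  Lemma~\ref{compress} to them. Now $F$ is standard near $\partial_+C$ and the
  discs, and the remaining products and balls are bounded by leaves. In each of
  these pieces $L$ runs along a monotone segment of the tree of leaves. A branch
  off this segment is a ball missing $L$, attached on the side of a saddle that
  has two leaves. As in Lemma~\ref{ball}, reduce it to one extremum and cancel
  this with the saddle. Then $F$ has no critical point in the products and one
  in each ball.

  So on each piece the leaves are determined up to a diffeomorphism preserving
  $L$, which we may take to be the identity on one boundary sphere. On the other
  end of a product it is then homotopic, and hence isotopic, to the identity
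  relative to the punctures, and it can be corrected in a collar. Thus two
  adapted functions have the same co-oriented leaves after paths and a
  diffeomorphism. Linear interpolation joins them.
\end{proof}

\begin{lemma}\label{invariance}
  Functions adapted to two bridge spheres are equivalent if and only if an
  orientation preserving homeomorphism carries one link and co-oriented sphere
  to the other.
\end{lemma}
\begin{proof}
  One direction is Lemma~\ref{adapted}. For the other we argue as
  in~\cite{Laudenbach}. Given $F$, choose a gradient-like field tangent to $L$
  with no flow line rising from a point of index $2$ to one of index $1$. The
  critical values can be reordered, keeping the field, so that a level
  $\Sigma(F)$ lies above the points of index at most $1$ and below the others.
  It is a bridge sphere, because each side is a neighbourhood of a tree and
  meets $L$ in an unknotted arc at each of $n$ vertices. Any two surfaces that
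  are transverse to the field and separate the critical points in this way are
  isotopic along the flow. This isotopy preserves $L$.

  The excluded flow lines have codimension two, so such fields can be chosen
  along any path. A birth--death point is counted with the pair it creates. A
  given $\Sigma(F)$ remains transverse and separating for nearby parameters, so
  its isotopy class is constant along the path. For the standard function of a
  bridge sphere, $\Sigma(F)$ is that sphere.
\end{proof}

\section{The graph $\X{N}$}\label{graph}

A \emph{pair of pants} is a compression body cut by one disc into two products.
Suppose that a sphere $S$ of a state is $\partial_+$ of the pairs of pants on
both sides, and that their discs $D$ and $E$ are disjoint. An \emph{exchange}
replaces $S$ by the union of $D$, $E$ and the annulus of $S$ between their
boundaries. This is the effect of interchanging the critical values of the two
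saddles of an adapted function.

\begin{definition}
  The vertices of $\X{N}$ are the isomorphism classes of oriented triangulations
  of $S^3$ with at most $N$ tetrahedra, together with a non-split link and a
  state for it, both subcomplexes. Two vertices are adjacent if one is obtained
  from the other by subdividing, by deleting a sphere, or by an exchange along
  discs in the $2$--skeleton.
\end{definition}

This graph is finite. It can be constructed, since there are algorithms to find
splitting spheres and compressing discs and to recognise spheres, balls,
products and unknotted arcs~\cite{Matveev}. By Lemma~\ref{adapted}, states in
the same component of $\X{N}$ have equivalent adapted functions.

A \emph{frame} is a finite cell decomposition $K$ of $S^3$ with $L$ in its
$1$--skeleton. Its \emph{size} is the number of simplices needed to triangulate
it. The \emph{width} of a graph with respect to $F$ is the greatest number of
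points in which a transverse level meets it. The width of a frame is that of its
$1$--skeleton. We put all paths in general position. Then a tiny circle has
width at most a universal constant, and a curve that closely follows an edge
path has width at most a constant times the length of the edge path and one more
than the width of the graph. We will use such curves without further comment.

\subsection*{The state of a function and a frame}

Let $Z$ be a thin smooth regular neighbourhood of the $2$--skeleton of $K$. Its
complement consists of balls, whose boundaries we call \emph{walls}. A
\emph{capped leaf} is a component of the intersection of a generic level with
$Z$, closed up by discs in these balls. Any finitely many capped leaves can be
made disjoint.

An \emph{event} is a critical point of $F$ in $Z$ or a critical point of
$F|\partial Z$. Passing an event changes the capped leaves by an isotopy or by
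one handle. So the regions between consecutive capped leaves are products, balls
and pairs of pants. Since $L$ is non-split, a capped leaf that misses $L$ bounds
a ball missing $L$. Discard all of these. What remains is modelled on a tree
with $2n$ ends, the extrema on $L$, and $2n-2$ branch points, the pairs of pants
whose three boundary spheres all meet $L$. Call these events \emph{essential}.
Choosing one capped leaf on each edge of this tree gives a state $\St(F,K)$ with
$4n-3$ spheres.

Take the levels that contain the chosen leaves, and compress them along their
circles in the walls, innermost first. By Lemma~\ref{compress} this shows that
\begin{equation}\label{represents}
  F\text{ is equivalent to a function adapted to }\St(F,K).
\end{equation}

\begin{proposition}\label{chain}
  Suppose that $(F,K)$ is joined to $(F',K')$ by a sequence of the following
  steps: a path of functions; an isotopy of the frame preserving $L$; adding or
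  removing a vertex that splits an edge, an edge that splits a face, or a face
  that splits a $3$--cell. If all sizes and widths are at most $W$, then
  $\St(F,K)$ and $\St(F',K')$ are joined in $\X{N}$, where $N$ is computable
  from $W$ and $n$.
\end{proposition}
\begin{proof}
  In this proof bounded means computably bounded in terms of $W$ and $n$. In a
  generic path a level fails to be transverse to $K$ at no more than two points.
  Near each it has one of the generic local forms, given by polynomials of
  degree at most three. So when $Z$ is thin, a level meets $Z$ in a band about
  its intersection with the $2$--skeleton, except in at most two small balls,
  where it has bounded complexity. Away from these balls a capped leaf meeting
  $L$ contains no closed curve lying in a face, since such a curve is a
  component by itself. It crosses the edges boundedly often, and its caps are
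  determined by their boundaries. Hence $K$, together with any $8n$ such leaves,
  has a triangulation of bounded size.

  The union of two choices of $\St(F,K)$ is a state, so the two choices are
  joined by adding and deleting spheres. Along a path, a generic choice keeps
  its combinatorial type for nearby parameters. It remains to look at the
  bifurcations of the events. Take capped levels just below and just above such
  a bifurcation.

  At a birth or death, or when a critical point of $F$ crosses a wall, there is
  at most one event between these levels on one side of the bifurcation. So the
  region between them contains at most one essential event, and the state can be
  chosen to persist.

  Otherwise two events pass each other. The state again persists, unless they
  lie in one region with four boundary spheres that all meet $L$. If three of
  these spheres are on the same side, the region is a compression body, and we
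  delete the middle leaf and put back the other one. If two are on each side,
  then one event is a merge and the other a split, and in one of the two orders
  the merge comes first. In the middle leaf for this order each event gives a
  compressing curve. For a saddle of $F$ it is a small circle. For a tangency
  with a wall it is a short arc near the tangency, closed up in a cap. These two
  small circles or arcs are disjoint and each separates the uncapped leaf, so
  the curves can be closed up disjointly. They bound discs of bounded complexity
  on opposite sides, and the bifurcation is the exchange along these discs.

  The same argument covers isotopies of $K$ and changes in the thickness of $Z$.
  Splitting an edge or a face does not change $Z$. To add a face, first place it
  very close and parallel to a disc in the boundary of its $3$--cell. The
  isotopy to its true position moves no edge, so it is an allowed step. The new
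  $Z$ is obtained from the old by hollowing out a very thin ball parallel to a
  disc in a wall. Outside arbitrarily short intervals about the old events, each
  level circle on this hollow either bounds a thin strip of the level or is
  parallel to a circle in the wall. So it bounds a disc missing $L$ in an old
  capped leaf. The new capped leaves meeting $L$ therefore differ from the old
  ones by an isotopy of bounded complexity. The old state is, up to this
  isotopy, a union of new capped leaves, and it is joined to the new state by
  adding and deleting spheres.
\end{proof}

\section{Reducing the width}\label{peaks}

Let $X\subset S^3\setminus L$ be a compact $3$--manifold and let $\Gamma\subset X$
be a union of arcs and circles, the \emph{edges}. Let $\Phi\subset X$ be a
$2$--complex containing $\Gamma$, whose \emph{faces} are compact surfaces,
embedded except for identifications along their boundaries. We allow two kinds
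of ends for the arcs. Either they all lie in $\partial X$ and are \emph{free} to
slide there, or they are all \emph{pinned} at local maxima of $F$ that are
higher than every other critical point of $F|\Gamma$. Several ends may be pinned
at one point. The faces may have further boundary. This is held fixed, except
that it may slide in $\partial X$ when the ends are free.

An arc $a$ of a level in a face is \emph{returning} if it cuts off a disc $U$
whose boundary consists of $a$, an arc $b$ in an edge and, if $b$ stops at a
free end, an arc in $\partial X$. We call $b$ the \emph{base}. If the interior
of $b$ misses the level then $U$ is a \emph{shortcut}. It is \emph{upper} or
\emph{lower} according to the side of the level on which $b$ lies. If there is a
returning arc based on some edge, an outermost one gives a shortcut on that
edge. An edge is \emph{heavy} for a level if it meets that level at least three
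times.

We use three kinds of \emph{modification}, all supported near shortcuts and away
from the fixed boundary:
\begin{itemize}
\item isotopies of $\Gamma$ in $X$, carrying $\Phi$ along;
\item the paths of Lemma~\ref{compress}, for discs in the interior of $X$;
\item when the ends are free, isotopies pushing $\partial X$ into $X$, under
  which the part of a level in $X$ changes only by boundary compressions and by
  gaining or losing discs.
\end{itemize}
Composing $F$ with ambient isotopies, we can always regard $X$, $\Gamma$ and
$\Phi$ as fixed and the outcome as a path. A free end is counted as an extremum
of $F|\Gamma$.

\begin{lemma}\label{sweep}
  Let $U$ be a shortcut. By modifications we can move its base to a small
  perturbation of its side $a$, restoring $F$ and $X$ at the end. Meanwhile
  $F|\Gamma$ changes only by lowering maxima, raising minima and cancelling
  adjacent extrema.

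  In the same way a horizontal arc of $\Gamma$ can be moved to another arc in
  its level, if the two bound a disc whose interior misses $\Gamma$. At a free
  end the boundary of this disc may include an arc of $\partial X$.
\end{lemma}
\begin{proof}
  By Lemma~\ref{compress}, make each maximal subdisc of $U$ that is filled by
  closed level curves nearly horizontal. Each remaining singular level curve,
  with these subdiscs attached, is now contractible. Say that the disc cut off
  from $U$ by a regular level arc is \emph{simple} if it is foliated by parallel
  arcs shrinking to a boundary point. We make these discs simple one after
  another, working towards $a$.

  At a singular curve, all adjacent sectors except the one leading to $a$ are
  already simple. Push $\Gamma$ across those that meet it, stopping just short
  of the singular level. This lowers a maximum or raises a minimum. Push
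  $\partial X$ across the others, stopping just beyond the singular level. This
  boundary compresses the levels that are passed. The disc now cut off by the
  next regular arc is nearly horizontal. We can tilt it to be simple, at the
  cost only of cancelling adjacent extrema on its base.

  Finally push $\Gamma$ across to $a$. The changes to $F$ and $X$ were supported
  away from the new position of $\Gamma$, so they can be undone. For the second
  statement the same procedure makes the whole disc nearly horizontal, and we
  slide the arc across it.
\end{proof}

\begin{theorem}\label{reduce}
  Let $F_s$ be a path. Let $W$ be at least the number of pinned ends and at
  least the width of $\Gamma$ at both ends of the path. Take three nearby
  parallel copies of $\Phi$ that meet only in $\Gamma$, and suppose that each
  has the following property.
  \begin{itemize}
  \item[$(*)$] For every generic function obtained from some $F_s$ by
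    modifications, a generic level that meets $\Gamma$ in more than $W$ points
    has a shortcut on a heavy edge.
  \end{itemize}
  Then modifications and reparametrisation turn $F_s$ into a path with the same
  ends along which $\Gamma$ has width at most $W$.
\end{theorem}

\begin{proof}
  Let $W'>W$ be the greatest width along the path. A \emph{peak} is a maximal
  interval of regular values of $F_s|\Gamma$ whose levels meet $\Gamma$ in $W'$
  points. It has a maximum of $F_s|\Gamma$ at its top and a minimum at its
  bottom, neither of them pinned. As $W'$ is maximal, a peak can appear or
  disappear only by shrinking to a point. Let $m$ be the greatest number of
  peaks for one value of $s$, and let $(s_1,s_2)$ be a maximal interval on which
  there are $m$. We replace this part of the path, slightly enlarged, by one
  that always has fewer than $m$ peaks and never has greater width. Induction on
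  $W'$, $m$ and the number of such intervals then proves the theorem.

  Follow one peak over $(s_1,s_2)$, and slightly beyond any end at which it
  survives. It sweeps out a region of the $(s,t)$--plane, which we shrink a
  little to a closed topological rectangle $R$. Near the top of $R$ a small disc
  under the maximum, chosen to miss the faces, serves as an upper shortcut.
  There are similar lower shortcuts near the bottom. We admit these small discs,
  and the shortcuts on heavy edges in the three copies of $\Phi$. Distinct
  admitted shortcuts at one level have disjoint interiors.

  \begin{claim}
    There is a path across $R$, from its left side to its right side, at each
    point of which there is both an upper and a lower admitted shortcut.
  \end{claim}

  Let $R_+$ and $R_-$ be the open sets on which there is an upper or a lower
  one, with its arc $a$ a transverse intersection. By general position a level
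  fails to be transverse to the three copies at no more than two points. So at
  each point of $R$ it is transverse to one whole copy. Apply $(*)$ to this copy
  at a nearby generic point. The resulting shortcut persists to the given point,
  so $R=R_+\cup R_-$. Thus the complements of $R_+$ and $R_-$ are disjoint
  compact sets. The first misses the top of $R$ and the second misses the
  bottom. So their union does not connect top to bottom, and its complement
  $R_+\cap R_-$ connects left to right. This proves the claim.

  Take a point $(s,t)$ of this path, with an upper shortcut $U$ and a lower
  shortcut $V$. Let $\Gamma^{UV}$ be obtained by replacing both bases by the
  corresponding level arcs. Perturb each horizontal stretch to have as few
  extrema as possible, putting a maximum just below $t$ and a minimum just
  above. No level gains points. Each level of the peak above $t$ loses points on
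  the base of $U$, and each level below $t$ loses points on the base of $V$. If
  the bases are adjacent, the two arcs form one monotone stretch and the
  conclusion is the same. So the chosen peak has gone and no other has been
  created. We will never have more than three bases in play at once. They cannot
  cover a whole edge, since either the edge is heavy or the discs are small. So
  the perturbation is always possible.

  Now follow the path across $R$, retracing the parameter $s$ where necessary.
  The pair $(U,V)$ can be chosen continuously, except for finitely many changes
  of one member at generic values of $s$. Suppose that $U$ changes to $U'$. If
  their bases are different, Lemma~\ref{sweep} takes both $\Gamma^{UV}$ and
  $\Gamma^{U'V}$ to the position in which all three bases are replaced. If the
  bases are equal, apply the second part of that lemma to $U\cup U'$. In neither
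  case does the number of peaks increase.

  At a side of $R$ where the chosen peak survives, there are only $m-1$ peaks,
  and Lemma~\ref{sweep} joins $\Gamma$ to $\Gamma^{UV}$ without adding any. At a
  side where it shrinks to a point, take $U$ and $V$ to be the small discs. Then
  $\Gamma^{UV}$ is a small perturbation of $\Gamma$ just beyond the bifurcation.

  Each new position of $\Gamma$ comes from the old one at the same parameter by
  sliding across discs with disjoint interiors. So the new path of embeddings is
  homotopic to the old one, and isotopy extension gives a path of functions with
  the same ends. General position is restored by perturbing $\Gamma$ and the
  faces.
\end{proof}

If we do not insist on keeping the ends of the path, the proof needs no
hypothesis on their width. In particular it applies to a single function.

\section{The rigid part of the exterior}\label{rigid}

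Cut the exterior of $L$ along its JSJ tori. The pieces are hyperbolic or Seifert
fibred. Unless $L$ is the unknot or the Hopf link, each Seifert piece has a
planar base orbifold of negative Euler characteristic. Its fibration is then
unique, and its essential annuli are vertical. Let $A$ be the disjoint union of
the following:
\begin{itemize}
\item a tubular neighbourhood of $L$;
\item for each hyperbolic piece, a copy $H_0$ of it lying in its interior;
\item each JSJ torus with Seifert pieces on both sides;
\item a tubular neighbourhood of each exceptional fibre.
\end{itemize}
For the unknot and the Hopf link only the first is present. Cutting $S^3$ along
$A$ leaves \emph{blocks} of the form $P\times S^1$, with $P$ a planar surface.

Give each $H_0$ its canonical decomposition into truncated convex ideal
polyhedra~\cite{EP}. Give each solid torus a decomposition with its core as an
edge and its other edges close to the core. The decompositions of the tori are
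chosen below.

From now on $F$ and $F'$ are two explicitly given planar functions for $L$. A
quantity is \emph{bounded} if it is at most a number computable from $L$, $n$,
$F$ and $F'$.

\begin{theorem}\label{rigidthm}
  Suppose that there is a path from $F$ to $F'\circ g$, where $g$ is a
  diffeomorphism equal to the identity near $A$. Then there is such a path along
  which the $1$--skeleton of $A$ has bounded width. The bound does not depend on
  $g$ or on the original path.
\end{theorem}

We treat the four kinds of component in turn. Each step is supported away from
the components already treated. The graphs whose width we reduce lie near $A$,
so their widths at the ends of the path are bounded. The first kind is
immediate, since $L$ has width at most $2n$. For the next two we need a lemma.

\begin{lemma}\label{hills}
  Let $T$ be a torus near $A$ and disjoint from $L$. The path can be
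  reparametrised and changed in a collar of $T$, keeping its ends, so that every
  generic level meets $T$ in a bounded number of inessential circles.
\end{lemma}
\begin{proof}
  Fix a collar $T\times[-1,1]$, and a bounded constant $c$ large enough for the
  ends of the path and for the construction below. A \emph{flattening} of $F_s$
  is a planar function with two properties. It has at most $c$ inessential
  circles on $T$ in each generic level. It agrees with $F_s$ outside a compact
  subset of the interior of $\mathcal D\times[-1,1]$, where $\mathcal D$ is a
  union of disjoint discs in $T$ bounded by regular level circles of $F_s$.

  Flattenings exist. Each maximal disc filled by inessential circles is adjacent
  to a singular level of $F_s|T$, and such a level has at most two singular
  points. Apply Lemma~\ref{compress} to these discs, slightly shrunk, leaving
  each with a tiny range of heights. If $G$ is such a flattening of $F_{s_0}$,
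  then $G+F_s-F_{s_0}$ is a flattening of $F_s$ for $s$ near $s_0$. By
  compactness it is enough to join any two flattenings of one function by a path
  with boundedly many inessential circles.

  The discs of the two flattenings are nested or disjoint, so we may suppose
  that they use the same $\mathcal D$. Apply Lemma~\ref{compress} to each disc
  of $\mathcal D$, for both functions, choosing the same critical value and the
  same side. After an isotopy they agree near $T$. They now differ only in
  disjoint balls that miss $T$, and Lemma~\ref{ball} joins them.
\end{proof}

\subsection*{Hyperbolic pieces}

Let $H$ be a slightly larger copy of $H_0$, with the decomposition extended to
it. Its \emph{ideal edges} are the edges that do not lie in $\partial H$. An
\emph{interior face} is a polygon whose sides are alternately ideal edges and
\emph{boundary edges}. The other faces are \emph{boundary faces}.

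Let $Q$ be the intersection of a generic level with $H$. Give a component of $Q$
with $b$ boundary circles the weight $2b-3$, with two exceptions. Its weight is
zero if $b\le1$, or if it is an annulus whose spanning arc is homotopic into
$\partial H$. Let $\Psi(Q)$ be the total weight. The components are planar, so a
compression or boundary compression splits $b$ into parts with sum $b$ or $b+1$,
or else lowers it by one. It follows that $\Psi$ never increases under these
operations, or under modifications in $H$.

Apply Lemma~\ref{hills} to $\partial H$. Then $\Psi$ is bounded along the path.
Indeed, cut the leaves that meet $\partial H$ along it and puncture them at $L$.
The total Euler characteristic is at least $-2n$. The only pieces of positive
Euler characteristic are discs, and their boundaries are inessential in
$\partial H$. So the pieces of negative Euler characteristic have bounded total
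weight. An annulus in $H$ with essential boundary is boundary parallel, and
there are boundedly many other annuli.

We use combinatorial area. Let $\varepsilon(e)\in(0,\pi)$ be the exterior
dihedral angle of a polyhedron at $e$. Suppose that a disc in a polyhedron has
boundary crossing ideal edges $e_1,\dots,e_m$ and passing $j$ times through
boundary faces. Its \emph{area} is
\[ \varepsilon(e_1)+\dots+\varepsilon(e_m)+\pi j-2\pi . \]
For a surface made of such discs, the areas add up to $-2\pi$ times its Euler
characteristic. By Rivin~\cite{Rivin}, the exterior angles along a simple cycle
in the dual graph of a convex ideal polyhedron add up to at least $2\pi$, with
equality only for a cycle around one vertex. Call a disc \emph{peripheral} if
$j=0$ and its boundary is such a cycle around a vertex.

\begin{claim}
  The ideal edges can be given bounded width, keeping $\Psi$ bounded.
\end{claim}
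\begin{proof}
  Apply Theorem~\ref{reduce} with $X=H$, with $\Gamma$ the ideal edges, whose
  ends are free, and with the interior faces. We verify $(*)$. Suppose that a
  level has no shortcut on a heavy edge. Then it has only boundedly many
  returning arcs.

  Compress $Q$ along its circles in the interior faces. Boundary compress it
  along arcs with both ends on one boundary edge. Then compress it inside the
  polyhedra and discard the components that miss the interior faces. The result
  $Q^*$ is a planar surface made of discs, with $-\chi(Q^*)\le\Psi(Q)$. It has
  the same points on the ideal edges as $Q$, and no new returning arcs.

  Consider a non-peripheral disc with no returning arc. We show that its area is
  at least $cm$, for a computable $c>0$. This is clear if $j\ge2$. If $j=0$, its
  boundary is a closed walk in the dual graph without backtracking, so Rivin's
  inequality makes its area positive.

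  If $j=1$, let $v$ be the ideal vertex whose boundary face is visited. Then
  $m\ge1$, and neither $e_1$ nor $e_m$ ends at $v$. Close up the walk by going
  round $v$ on the side with angle sum at most $\pi$. The closed walk contains a
  simple cycle, so its angle sum is at least $2\pi$. If equality holds, it goes
  round another vertex, and the added part crosses at most one edge and has
  angle sum less than $\pi$. In either case the disc has positive area. Since
  area grows linearly with $m$, the constant $c$ exists.

  A disc with a returning arc has area at least $cm-2\pi$. So the non-peripheral
  discs meet the ideal edges boundedly often. It follows that the numbers of
  peripheral discs at adjacent corners of the polyhedra differ by a bounded
  amount.

  If the level met the ideal edges very often, there would therefore be a torus
  of $\partial H$ with at least three peripheral discs at each of its corners.
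  Every edge ending on that torus would be heavy, and so would carry no
  returning arc. Then in each corner of a face the points of the two ideal edges
  nearest the torus are joined by an arc. These arcs bound peripheral discs,
  which fit together into a torus component of $Q^*$. This is impossible.
\end{proof}

The boundary edges of $H$ may still have large width. Those of $H_0$ lie in the
interior faces of $H$, and end at vertices on the ideal edges. Along the whole
path, create a pair of critical points of indices $2$ and $3$ at each of these
vertices, so that the vertex is a local maximum, and raise it high enough to be
pinned. This does not increase $\Psi$, and it adds a bounded amount to the width
of the ideal edges. At the ends of the path we append the births.

\begin{claim}
  The boundary edges of $H_0$ can be given bounded width.
\end{claim}
\begin{proof}
  Apply Theorem~\ref{reduce} to these edges, with $X=H$ and the ideal edges
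  fixed. The faces are all those of $H_0$, together with the \emph{outer
  rectangles} that lie between $\partial H_0$ and $\partial H$ in the interior
  faces of $H$. Suppose that a level has no shortcut on a heavy edge.

  Compress $Q$ along its circles in these faces and inside the polyhedra of
  $H_0$, obtaining $Q^*$. Discard closed components inside a polyhedron, and cap
  off the circles inside a boundary face. Let $Q_0=Q^*\cap H_0$. Each boundary
  circle of $Q_0$ crosses an edge of $\Gamma$. With boundedly many exceptions,
  the arc leaving such a crossing in the outer rectangle reaches $\partial H$.
  So all but boundedly many of the pieces of $Q^*\setminus Q_0$ adjacent to
  $Q_0$ are not discs. Hence $-\chi(Q_0)$ exceeds $\Psi(Q)$ by at most a bounded
  amount.

  Only boundedly many discs of $Q_0$ meet an ideal edge or an edge of $\Gamma$
  that is not heavy. Any other disc has $m=0$ and no returning arc, so $j\ge2$.
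  If $j=2$, it passes through two different faces that share two ideal vertices,
  so it is a \emph{band} around their common ideal edge. Every disc has area at
  least $\pi j-2\pi$. Therefore the discs other than bands meet $\Gamma$
  boundedly often. In particular, the numbers of bands about an ideal edge $e$
  in consecutive polyhedra differ by a bounded amount.

  Suppose that there are very many bands about $e$. Then the edges of $\Gamma$
  at both ends of $e$ are heavy. So the arcs nearest each end close up into
  circles about it, and all but boundedly many of these circles bound
  \emph{tubes}, that is, annuli made entirely of bands. All but boundedly many
  tubes are joined to $\partial H$ at both ends through the outer rectangles.

  Such a tube lies in a component of $Q^*$ containing an arc homotopic to $e$,
  and so in a component of positive weight. The cores of $k$ such tubes cut
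  these planar components into more than $k$ pieces, each containing a boundary
  circle. Thus $k\le2\Psi(Q)$, which proves $(*)$.
\end{proof}

\subsection*{Tori between Seifert pieces}

Call a slope on a torus in $S^3$ \emph{planar} if its curves are unknotted and
have self-linking number zero in the framing given by the torus. There are at
most two planar slopes. If a sphere meets the torus transversely in an essential
circle, that circle has planar slope, since the two surfaces give it the same
framing.

Let $T$ lie between Seifert pieces $Y$ and $Y'$. There are essential surfaces
$R\subset Y$ and $R'\subset Y'$ that meet $T$ in the same non-planar slope $a$.
To see this, recall that in a piece with at least two boundary tori, every slope
on $T$ is realised by a horizontal or vertical surface. At most one of the two
pieces has just one boundary torus. It is then the exterior of a non-trivial
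torus knot, and we take $a$ to be its longitude, which is knotted.

Let $X$ be $Y\cup Y'$, slightly shrunk, and apply Lemma~\ref{hills} to
$\partial X$. Let $\Gamma$ consist of the curves of $\partial R$ and
$\partial R'$ in $T$, taken to be disjoint. The faces are $R$, $R'$ and the
annuli of $T\setminus\Gamma$.

\begin{claim}
  These edges can be given bounded width.
\end{claim}
\begin{proof}
  Suppose that a level has no shortcut on a heavy edge. A heavy edge then has no
  more points than its neighbours in $T$. So we may assume that every edge is
  heavy, and that there are no returning arcs. The inessential circles on $T$
  miss $\Gamma$. The essential circles have a planar slope $\sigma$ and meet
  each edge minimally. So to prove $(*)$ we must bound their number.

  Compress the level along its inessential circles in $T\cup\partial X$. Cut it
  along these tori and puncture it at $L$. No piece is a disc, so the pieces of
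  negative Euler characteristic have at most $6n$ boundary circles in all. Only
  boundedly many pieces were altered by the compressions along $\partial X$.

  The fibres of $Y$ and $Y'$ have different slopes on $T$, so we may suppose
  that $\sigma$ is not the fibre of $Y$. If there were very many essential
  circles on $T$, one would lie on an annulus in $Y$ not altered near
  $\partial X$. This annulus is not vertical, so it is boundary parallel. Since
  $\sigma\neq a$, it meets $R$ in an arc. That arc is homotopic into $T$, so it
  is inessential in $R$. It is therefore returning, a contradiction.
\end{proof}

Keep one of these edges, and call it $a$ as well. Pin a point of it, as above,
and choose a loop $b\subset T$ at that point which crosses $a$ once and has no
other point in common with it. The cell decomposition of $T$ has $1$--skeleton
$a\cup b$.

Apply Theorem~\ref{reduce} to $b$, with $a$ fixed and with the single face
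$T\setminus(a\cup b)$. A level meets the annulus $T\setminus a$ in inessential
circles and boundedly many arcs. Suppose that it has no returning arc on $b$.
Then the circles miss $b$, and each arc that does not cross the annulus meets
$b$ at most once. The arcs that do cross it wind some number $k$ of times
relative to $b$, up to an error of one.

A generic function on $T$ has an essential level circle. This has a planar slope
$\sigma$, and its crossing arcs do not cross the arcs just considered. So
$|\sigma\cdot b|$ differs from $|k|\,|\sigma\cdot a|$ by a bounded amount. As
$\sigma\cdot a\neq0$, the number $k$ is bounded. This proves $(*)$, and so $b$
too can be given bounded width.

\subsection*{Exceptional fibres}

The boundary of each Seifert piece, extended up to the components of $A$ already
treated, now has a cell decomposition of bounded width. So it contains a regular
fibre of bounded width. Let $\Gamma$ be the union of the exceptional fibres. As
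faces take disjoint vertical annuli joining them to parallel copies of this
fibre.

If there is no returning arc on an exceptional fibre, every arc leaving it
reaches the boundary fibre. So $(*)$ holds. Apply Theorem~\ref{reduce}, and then
take thin tubes about the exceptional fibres. This completes the proof of
Theorem~\ref{rigidthm}. \qed

\section{The blocks}\label{blocks}

Let $P\times S^1$ be a block, and let $c_0,\dots,c_k$ be the boundary curves of
the section $P$. We cannot expect to bound the width of a fixed cell
decomposition of the block, because $g$ is arbitrary there. Instead we let the
decomposition change.

\begin{lemma}\label{section}
  The curves $c_i$ can be chosen so that no section with this boundary contains
  an essential simple closed curve of self-linking number zero.
\end{lemma}
\begin{proof}
  Such a curve $\gamma$ separates $c_0$ from a non-empty set
  $\{c_i\}_{i\in I}$. Its self-linking number is the value of the Seifert form
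  of the section on $\sum_{i\in I}[c_i]$. This depends only on the curves $c_i$,
  their linking numbers and their framings by the boundary tori.

  Change the section by adding $q_i$ fibres to $c_i$ for $i\ge1$, and
  subtracting their sum from $c_0$. This adds $\sum_{i\in I}q_i$ fibres to the
  slope of $\gamma$ on the vertical torus through it. Only two slopes on a torus
  in $S^3$ have self-linking number zero. So each $I$ excludes at most two
  values of this sum, and the $q_i$ can be chosen to avoid them all.
\end{proof}

Fix such curves, a point $x_i\in c_i$, and the fibre through each $x_i$. Add
them to the cell decomposition of $A$, running close to its edges, so that they
have bounded width along the path. By Lemma~\ref{section}, a generic level meets
any section with this boundary in inessential circles and boundedly many arcs.

A \emph{cut system} $\alpha$ is a set of $k$ arcs in $P$, with disjoint
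interiors and with ends among the $x_i$, that cuts $P$ into a disc. Let $\theta$
be a diffeomorphism of the block that is the identity on the boundary. The image
under $\theta$ of $P\cup(\alpha\times S^1)$ cuts the block into a ball. Its only
edges off the boundary are the arcs $\theta(\alpha)$. Call this decomposition
$(\theta,\alpha)$. Our frame $K$ consists of the decomposition of $A$, together
with $(\mathrm{id},\alpha_0)$ in each block for some fixed $\alpha_0$.

\begin{lemma}\label{arcs}
  Fix $\theta$ and a function on the path. There is a cut system of bounded
  width. Any two cut systems of bounded width are joined by a sequence of cut
  systems of bounded width in which consecutive terms have disjoint interiors.
\end{lemma}
\begin{proof}
  The components of the levels in $\theta(P)$ form a graph. Join $x_0$ to each
  $x_i$ by an arc lying over a simple path in this graph. Such an arc meets each
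  regular component at most once. It avoids the closed components, because they
  cut off discs containing none of the $x_i$. So it has bounded width. Take a
  subtree of the union of these arcs that connects the $x_i$, and push apart its
  paths from $x_0$ to the other $x_i$. This gives a cut system of bounded width.

  For the second statement we use the usual surgery on
  arcs~\cite{HatcherArcs}. Let the systems be $\alpha$ and $\alpha'$. Follow an
  arc of $\alpha'$ from one end until it first meets an arc of $\alpha$. Joining
  this initial segment to the two halves of that arc gives two new arcs, and one
  of them can replace it in the cut system. The new system is disjoint from the
  old and meets $\alpha'$ less often. Repeat until the system is disjoint from
  $\alpha'$.

  At every stage each arc consists of a subarc of the original $\alpha$ and at
  most two segments parallel to $\alpha'$. So all the widths are bounded.
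\end{proof}

\begin{proposition}\label{blockprop}
  Under the hypothesis of Theorem~\ref{rigidthm}, $(F,K)$ is joined to
  $(F'\circ g,\,g^{-1}K)$ by steps as in Proposition~\ref{chain}, with bounded
  sizes and widths.
\end{proposition}
\begin{proof}
  The blocks can be treated independently. To pass between two disjoint cut
  systems, add the new arcs and the vertical faces over them, and then remove
  the old faces and arcs. These are allowed steps. A cut system of bounded width
  keeps bounded width under a small change of the function or of $\theta$. So by
  compactness and Lemma~\ref{arcs} we can follow any path of functions, and any
  isotopy of $\theta$. Each time we return to a cut system given by the first
  part of that lemma, so the bounds do not accumulate. First follow the path of
  Theorem~\ref{rigidthm}, with $\theta$ the identity.

  Let $\tau_i$ be the twist in the direction of the fibre, supported in a thin
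  collar of the $i$th boundary torus. Every diffeomorphism of $P\times S^1$
  fixing the boundary is isotopic, relative to the boundary, to a product of the
  $\tau_i^{\pm1}$ and a map $f\times\mathrm{id}$ \cite[\S25]{Johannson}.

  We can pass from $(\theta,\alpha)$ to $(\theta\tau_i^{\pm1},\alpha)$ as
  follows. After a small perturbation the two sections have disjoint interiors,
  and the vertical faces are the same. The new arcs lie in these faces and
  closely follow the old arcs and a boundary fibre, so they have bounded width.
  Add the new arcs and section, remove the old ones, and choose a cut system
  again by Lemma~\ref{arcs}.

  The map $f\times\mathrm{id}$ only changes the cut system. So we can reach
  $\theta=g^{-1}$. Finally, $g^{-1}(\alpha_0)$ has the same width for $F'\circ g$
  as $\alpha_0$ has for $F'$, which is bounded. One more use of
  Lemma~\ref{arcs} takes us to $(g^{-1},\alpha_0)$.
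\end{proof}

\section{Calculating the double cosets}\label{calc}

\begin{proof}[Proof of Theorem~\ref{main}]
  Let $L$ and $L'$ be the plat closures of $\beta$ and $\beta'$. We must decide
  whether their co-oriented bridge spheres are related by an orientation
  preserving homeomorphism.

  Every bridge sphere of a split link meets some splitting sphere in a single
  circle~\cite{HS}. By induction it is the distant sum of the bridge spheres of
  the non-split factors, each obtained by forgetting the other components. So
  two bridge spheres are homeomorphic exactly when their factors can be matched
  in homeomorphic pairs. The factors can be computed~\cite{Matveev}, so we may
  assume that $L$ and $L'$ are non-split.

  Compute the JSJ decompositions, the Seifert fibrations, the hyperbolic
  structures and the canonical decompositions \cite{JT,Kuperberg,Weeks}. This
  gives the rigid parts $A$ and $A'$, and the frame $K$ for $L$.

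  Any homeomorphism $(S^3,L)\to(S^3,L')$ is isotopic to one that takes $A$ to
  $A'$ and, by Mostow--Prasad rigidity, is cellular on the hyperbolic pieces. On
  a torus or solid torus of $A$ its isotopy class is determined by its action on
  the first homology of the torus. This action preserves the pair of slopes of
  self-linking number zero, so there are finitely many possibilities. Thus the
  restriction to $A$ lies, up to isotopy, in a finite computable list.

  For each member of the list we can decide whether it extends over the blocks,
  by the homeomorphism algorithm for Haken manifolds with boundary
  pattern~\cite{Matveev}. When it does we can find an extension. This gives
  diffeomorphisms $h_1,\dots,h_r$ with the following property. Every orientation
  preserving diffeomorphism $(S^3,L)\to(S^3,L')$ is isotopic to $h_j\circ g$,
  for some $j$ and some $g$ that is the identity near $A$.

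  Construct functions $F$ and $F'$ adapted to the two bridge spheres. All these
  data can be taken semialgebraic, sufficiently differentiable and in general
  position. Then the widths we need, and the states $\St(F,K)$ and
  $\St(F'\circ h_j,K)$, can be computed. Let $N$ be given by
  Propositions~\ref{blockprop} and~\ref{chain}, large enough for all the pairs
  $F$, $F'\circ h_j$. Construct $\X{N}$, and answer yes if and only if
  $\St(F,K)$ lies in the same component as some $\St(F'\circ h_j,K)$.

  If the answer is yes, then $F$ and $F'$ are equivalent by \eqref{represents}
  and Lemma~\ref{adapted}. So the braids lie in the same double coset, by
  Lemma~\ref{invariance}.

  Conversely, suppose that they lie in the same double coset. By
  Lemma~\ref{invariance} there is a path from $F$ to $F'\circ h_j\circ g$, for
  some $j$ and $g$ as above. Propositions~\ref{blockprop} and~\ref{chain} join
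  $\St(F,K)$ in $\X{N}$ to $\St(F'\circ h_j\circ g,\,g^{-1}K)$. The map $g$
  carries this state to $\St(F'\circ h_j,K)$, so the two are the same vertex.
  The answer is therefore yes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{list}]
  By the reduction above we may assume that the link $L$ is non-split. Apply
  Sections~\ref{rigid} and~\ref{blocks} to a single planar function, dropping
  the conditions on the ends of the path. The function is deformed until some
  frame of bounded size has bounded width, and the bounds now depend only on $L$
  and $n$. So every $n$--bridge sphere of $L$ is represented by a vertex of
  $\X{N}$, for a computable $N$.

  Select the vertices whose link is $L$, using the algorithm for link
  equivalence~\cite{Matveev}. For each, construct an adapted function and the
  bridge sphere $\Sigma(F)$ of Lemma~\ref{invariance}. Find a braid for it by
  searching through all braids and all combinatorial equivalences. Finally,
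  remove repetitions by Theorem~\ref{main}.
\end{proof}

\end{document}
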